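\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\theoremstyle{plain}
\theoremheaderfont{\normalfont\bfseries}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theorembodyfont{\rmfamily}
\newtheorem{definition}{Definition}[section]

\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\medskip}
\numberwithin{equation}{section}
\def\qed{\hfill\vrule height6pt width6pt depth0pt}
\newcommand{\R}{{\bf R}}
\newcommand{\X}{{\bf X}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\spt}{{\rm spt}}

\begin{document}

\begin{center}
\large
The Michael--Simon inequality in normed spaces and in $L^p$
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}

We bound the mass of a $k$-dimensional chain or varifold in $L^p$, $1\le p\le\infty$, by its first variation, with a constant depending only on $k$. Mass is measured by the inscribed Riemannian volume or, when $k=2$, by Hausdorff area. In $\R^n$ we prove the inequality for every even convex integrand on hypersurfaces, and for every integrand satisfying the atomic condition in any codimension.

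\bigskip\bigskip

In 2004, Adams [AD] introduced flat chains with arbitrary coefficients in a Banach space, with a lower semicontinuous mass and a compactness theorem intended for variational problems. De Pauw and Hardt [DH] later developed rectifiability, and Plateau's problem for Hausdorff measure was studied in [BI2, DV]. The basic estimate for \emph{minimizers} in this setting is the isoperimetric inequality of Gromov [GR] and Wenger [WE]. It is used by comparison with a competitor, so it says nothing about other critical points of mass.

In Euclidean space, critical points are governed by the inequality of Michael and Simon [MS] and Allard [A1], which bounds mass by first variation. It gives a Sobolev inequality, lower density bounds and compactness. The classical proof rests on the monotonicity formula, and Allard [A2] showed that this formula is special to the Euclidean area. Guth [GU] remarks that the proof does not adapt to Banach spaces. The purpose of this paper is to prove the inequality without monotonicity.

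Write $\Theta_*(\mu,x)$ and $\Theta^*(\mu,x)$ for the lower and upper limits of $r^{-k}\mu(B(x,r))$ as $r\downarrow0$. The first variation of an area functional has the form $Y\mapsto\int\tr(T\,DY)\,d\mu$, where the operator $T(x)$ is the \emph{stress} of the tangent plane at $x$. Precise definitions are in Section 1. Our main result is the following.

\begin{theorem}\label{main}
Let $k\ge2$ and let $\X$ be a space $L^p$, $1\le p\le\infty$, or $C(K)$. Let $\mu$ and $\sigma$ be finite Radon measures on $\X$ and $T$ a field of operators satisfying these conditions:
\begin{enumerate}
\item Each $T(x)$ is a stress of the inscribed Riemannian $k$-volume, or $k=2$ and each $T(x)$ is a stress of Hausdorff area.
\item $\Theta_*(\mu,x)\ge1$ for $\mu$-almost every $x$.
\item The first variation of $(\mu,T)$ is controlled by $\sigma$.
\end{enumerate}
Then $\mu(\X)^{(k-1)/k}\le C\,\sigma(\X)$, where $C$ depends only on $k$.
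\end{theorem}

The theorem applies to polyhedral chains with coefficients in any discrete normed group, and it includes $\ell^\infty$, the space in which Gromov's fillings are taken. Behind it is a finite dimensional statement which replaces the monotonicity formula by a bound in measure.

\begin{theorem}\label{finite}
Let ${\cal K}$ be a compact convex set of $n\times n$ matrices, all of rank at least $k$. There are $C,\epsilon>0$ with the following property. Suppose that $T$ takes values in ${\cal K}$, that $\sigma$ controls the first variation of $(\mu,T)$, and that $\sigma(\R^n)\le J\mu(\R^n)^{(k-1)/k}$ with $J>0$. Then
\begin{equation}
\mu\{x:\Theta^*(\mu,x)>\lambda J^k\}\le C\lambda^{-\epsilon}\mu(\R^n)\qquad\hbox{for all }\lambda>0.
\end{equation}
\end{theorem}

The rank condition is also necessary. It holds for every even convex integrand on hypersurfaces. Thus the Michael--Simon inequality holds for hypersurfaces in every finite dimensional normed space, whether area is measured by Hausdorff measure, by the Holmes--Thompson volume or by the mass of [AD]. The rank condition is also the first half of the atomic condition of De Philippis, De Rosa and Ghiraldin [DDG].

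The closest earlier result known to us is due to De Philippis and Pigati [DP]. Building on an unpublished manuscript of Almgren, they prove the inequality for surfaces in $\R^3$ and convex integrands close to the area. Qualitative consequences of rank conditions, namely absolute continuity and rectifiability, are in [DR, DDG, ADHR]. We know of no earlier proof for general convex integrands, or with a dimension-free constant outside Hilbert space. The finite dimensional question is under active study, and independent work on it may exist.

We use several ideas from elsewhere. The vector field in Section 3 is a dual form of Allard's strong constancy lemma [A3]. Charging a loss of regularity to the variance of a bounded martingale follows the spirit of [ASW]. The choice of radii in Section 5 is that of [GR, WE]. Trace estimates from John's decomposition go back to Burago and Ivanov [BI1], and a related two-point condition on stresses appears in [DT].

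Section 1 fixes definitions and computes the stresses, and Section 2 treats restrictions. In Section 3 we cut a measure on $\R^n$ into pieces whose isoperimetric ratios are not much worse than the original one. Either the density is bounded on a definite part of the measure, or the mean stress varies by a definite amount among the pieces. Since the stress is bounded, the second alternative cannot occur too often, and this gives Theorem \ref{finite} in Section 4. In Section 5 we find a region of a Banach space in which the measure lies near a bounded number of points. Section 6 maps that region to a space of bounded dimension and proves Theorem \ref{main}. Section 7 draws the consequences for supports and compactness.

Two questions remain open here. Our proof uses a uniform approximation property of $\X$, and we do not know whether Theorem \ref{main} holds in every Banach space. In codimension at least two, we do not treat the mass of [AD] itself, or Hausdorff measure with $k\ge3$.

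\section{Preliminaries}

Throughout, $k\ge2$, $\X$ is a real Banach space, balls are open, and measures are finite Radon measures. On $\R^n$ we use the Euclidean norm. For a matrix $A$, $|A|$ is the Hilbert--Schmidt norm and $s_k(A)$ is the $k$th largest singular value.

\subsection{First variation}

A function on $\X$ is \emph{cylindrical} if it is a $C^1$ function, with bounded gradient, of finitely many elements of $\X^*$. A \emph{test field} is a finite sum $Y=\sum\psi_je_j$, where $e_j\in\X$ and the $\psi_j$ are bounded cylindrical functions. A \emph{field of operators} is a uniformly bounded family $T(x):\X\to\X$, with ranges in a fixed separable subspace, such that $x\mapsto f(T(x)e)$ is Borel for all $e\in\X$ and $f\in\X^*$.

\begin{definition}
The measure $\sigma$ \emph{controls} (the first variation of) $(\mu,T)$ if
\begin{equation}
\Big|\int\tr(T\,DY)\,d\mu\Big|\le\int\|Y\|\,d\sigma
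\end{equation}
for every test field $Y$.
\end{definition}

For a varifold, $\mu$ is the weight measure and $T(x)$ is the mean stress of the planes at $x$. For a polyhedral chain $\sum g_i[P_i]$ with non-overlapping faces, $\mu$ is the sum of $|g_i|$ times the volume on $P_i$, and $T$ is a stress $T_i$ of the plane of $P_i$. Since $\tr(T_i\,DY)$ is the divergence of $T_iY$ along $P_i$, the first variation is then carried by the $(k-1)$-dimensional faces. It vanishes on those where the adjacent faces balance.

\subsection{Mass}

\begin{definition}
A \emph{$k$-stress with constant $\beta$} is an operator
\begin{equation}\label{stress}
Te=k\int f_v(e)\,v\,d\gamma(v).
\end{equation}
Here $\gamma$ is a probability measure on the unit sphere of a $k$-dimensional subspace $\Pi$, the $f_v\in\X^*$ are weak* measurable with $\|f_v\|=f_v(v)=1$, and $\int g(v)^2d\gamma(v)\le\beta$ whenever $g\in\X^*$, $\|g\|\le1$.
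\end{definition}

Recall that the $2$-summing norm $\pi_2(T)$ is the least $b$ such that $\sum\|Te_i\|^2\le b^2\sup_{\|f\|\le1}\sum f(e_i)^2$ for all finite families $\{e_i\}$. It is an ideal norm. The eigenvalues of an operator $A$ on a finite dimensional normed space, counted with algebraic multiplicity, satisfy
\begin{equation}\label{weyl}
\sum|\lambda_i(A)|^2\le\pi_2(A)^2;
\end{equation}
see [PI].

\begin{lemma}\label{stresslemma}
Let $T$ be a $k$-stress with constant $\beta$. Then $\|T\|\le k$, $\pi_2(T)\le k\sqrt\beta$, and for every bounded operator $S$,
\begin{equation}
\tr(ST)=k\int f_v(Sv)\,d\gamma(v)\le k\|S\|.
\end{equation}
\end{lemma}
\begin{proof}
The norm bound is clear, and the trace formula follows by expanding $v$ in a basis of $\Pi$. If $\|g\|\le1$, Cauchy--Schwarz gives $g(Te)^2\le k^2\beta\int f_v(e)^2d\gamma$. Take the supremum over $g$ and sum over $e=e_i$.
\qed
\end{proof}

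The \emph{inscribed Riemannian volume} [IV] on a $k$-dimensional subspace $\Pi$ is the Lebesgue measure of the Euclidean structure whose unit ball is the ellipsoid of largest volume in the unit ball of $\Pi$. By John's theorem there are contact points $v_j$ and weights $c_j>0$ with $\sum c_j=k$ and $\sum c_j\langle e,v_j\rangle v_j=e$ on $\Pi$. Each functional $\langle\cdot,v_j\rangle$ has norm one; let $f_j$ be a norm one extension to $\X$. We call $T=\sum c_jf_j(\cdot)v_j$ a stress of this volume.

The mass of [AD] assigns to a parallelogram $[w_1,\ldots,w_k]$ the supremum of $|\det(f_i(w_j))|$ over functionals of norm one, as one sees by unwinding its inductive definition. It therefore differs from the inscribed Riemannian volume by a factor of at most $k^{k/2}$.

For \emph{Hausdorff measure}, let $\gamma$ be the radial projection of the uniform probability measure on the unit ball of $\Pi$. We call (\ref{stress}), with any admissible choice of the $f_v$, a stress of Hausdorff measure.

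\begin{lemma}\label{areas}
\emph{(Stresses of the Two Volumes)}
In both cases the Jacobian of $I+S$ on $\Pi$ is at least $1+\tr(ST)+O(\|S\|^2)$. The inscribed Riemannian stresses have constant $1/k$, and the Hausdorff stresses have constant $(k+2)/(3k)$.
\end{lemma}
\begin{proof}
In the first case $T$ is a projection onto $\Pi$, and $|Te|^2\le\sum c_jf_j(e)^2$ in the Euclidean norm of $\Pi$. Let $\Pi'$ be another $k$-plane with its own Euclidean structure. A functional of norm at most one has Euclidean norm at most one on $\Pi'$. Hence $T:\Pi'\to\Pi$ has squared Hilbert--Schmidt norm at most $k$, and so has Jacobian at most one. The Jacobian of $I+S$ on $\Pi$ is therefore at least $\det(T(I+S)|_\Pi)=1+\tr(ST)+O(\|S\|^2)$. Also $\sum c_jg(v_j)^2\le1$ when $\|g\|\le1$.

In the second case, polar coordinates show that the Jacobian is
\begin{equation}
\Big(\int\|v+Sv\|^{-k}d\gamma\Big)^{-1}\ge\Big(\int(1+f_v(Sv))^{-k}d\gamma\Big)^{-1},
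\end{equation}
and we expand the right side. If $\|g\|\le1$, the distribution of $g$ on the unit ball of $\Pi$ is even, log-concave and supported in $[-1,1]$. Its second moment, which equals $\frac k{k+2}\int g^2d\gamma$, is thus at most $1/3$.
\qed
\end{proof}

So $T$ is the derivative of the volume wherever that derivative exists. Elsewhere it is a subgradient, and our results hold for any measurable choice. In both cases of Theorem \ref{main} we have
\begin{equation}\label{beta}
\beta<\frac1{k-1}.
\end{equation}

\subsection{Approximation}

\begin{definition}
$\X$ has the \emph{uniform metric approximation property} with function $\varrho$ if the following holds. Given $N$ points of $\X$ and $\eta>0$, there is an operator $S$ which fixes these points, with $\|S\|\le1+\eta$ and ${\rm rank}\,S\le\varrho(N,\eta)$.
\end{definition}

The next lemma is due to Pe{\l}czy\'nski and Rosenthal [PR]. We include the short proof.

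\begin{lemma}\label{uap}
The spaces $L^p$, $1\le p\le\infty$, and $C(K)$ have this property, all with the same function $\varrho$.
\end{lemma}
\begin{proof}
Let $\{e_i\}$ be an Auerbach basis of the span of the points, with biorthogonal functionals $e_i^*\in\X^*$ of norm one. Let $\tau=\min(1,\eta/N^2)$.

If $p<\infty$, put $g=\sum|e_i|$. Divide $\{g>0\}$ into at most $(3/\tau)^N$ sets $E$ on which every $e_i/g$ oscillates by at most $\tau$, and let
\begin{equation}
S_0u=\sum_E\frac{\int_Eug^{p-1}}{\int_Eg^p}\,g1_E.
\end{equation}
For $C(K)$, which includes $L^\infty$, cover $K$ by at most $(3/\tau)^N$ nonempty open sets $E$ on which every $e_i$ oscillates by at most $\tau$. Let $S_0u=\sum u(t_E)\varphi_E$, where $t_E\in E$ and $\{\varphi_E\}$ is a subordinate partition of unity.

In both cases $\|S_0\|\le1$ and $\|S_0e_i-e_i\|\le N\tau$. Take $S=S_0+\sum e_i^*(\cdot)(e_i-S_0e_i)$.
\qed
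\end{proof}

\section{Restrictions}

We need to control the first variation after multiplying $\mu$ by a cutoff, or restricting it to a superlevel set.

\begin{lemma}\label{restrict}
Let $\sigma$ control $(\mu,T)$. Suppose either that $g$ is cylindrical and $w$ is a bounded Borel function with $\|dg\circ T\|\le w$, or that $g$ is $1$-Lipschitz and $w=\sup\|T\|$.
\begin{enumerate}
\item If $h:\R\to[0,1]$ is $C^1$ with bounded derivative, then $h(g)\sigma+|h'(g)|w\mu$ controls $(h(g)\mu,T)$.
\item For almost every $t$, the pair $(\mu\llcorner\{g>t\},T)$ is controlled by a measure of total mass $\sigma\{g>t\}+2q(t)$, where $q(t)=-\frac d{dt}\int_{\{g>t\}}w\,d\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g$ is cylindrical, then $h(g)Y$ is a test field, and
\begin{equation}
\tr\big(T\,D(h(g)Y)\big)=h(g)\,\tr(T\,DY)+h'(g)\,dg(TY).
\end{equation}
This gives the first statement in that case.

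If $g$ is $1$-Lipschitz, let $\{x_i\}$ be dense in a closed separable subspace carrying $\mu$ and $\sigma$. Choose finitely many norm one functionals $f_l$ which norm all $x_i-x_{i'}$ with $i,i'\le j$. The function $\min_{i\le j}(g(x_i)+\max_l|f_l(x-x_i)|)$ is $1$-Lipschitz and agrees with $g$ at $x_1,\ldots,x_j$. Mollifying it in finitely many directions, we obtain $1$-Lipschitz cylindrical functions converging to $g$ pointwise on the subspace. The first statement follows by dominated convergence.

For the second, let $h$ rise from $0$ to $1$ on $[t,t+\tau]$ with $|h'|\le2/\tau$. Disintegrate $w\mu$ with respect to $g$, and apply Lebesgue's differentiation theorem to a countable family of bounded continuous functions which determines weak convergence. For almost every $t$, the measures $\tau^{-1}w\mu\llcorner\{t<g<t+\tau\}$ then converge weakly to a measure of mass $q(t)$. Let $\tau\downarrow0$ in the first statement.
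\qed
\end{proof}

Restriction to an open set does not change the densities at points of that set.

\section{Splitting}

In this section and the next, $\X=\R^n$ and $|T|\le\Lambda$. If $\mu(U)>0$, we write $T_U$ for the mean of $T$ over $U$ with respect to $\mu$. Sets of measure zero are ignored in the integrals below.

\begin{lemma}\label{split}
\emph{(Splitting)}
Let $m=\mu(\R^n)>0$ and let $A$ be the mean of $T$. Suppose that $s_k(A)\ge s>0$ and that $\sigma$ controls $(\mu,T)$, with $\sigma(\R^n)\le Jm^{(k-1)/k}$ and $J>0$. Then there are a closed set $R$, open sets $U_a$ of measure $m_a$, and numbers $J_a\ge0$, depending measurably on $a\in{\bf N}\times(0,1)$, such that:
\begin{enumerate}
\item $1_R+\int1_{U_a}da=1$.
\item $\Theta^*(\mu,x)\le C_0J^k$ for $x\in R$.
\item For almost every $a$, $(\mu\llcorner U_a,T)$ is controlled by a measure of mass $J_am_a^{(k-1)/k}$, and $\int m_aJ_a\,da\le C_1Jm$.
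\item $\mu(R)+\int m_a|T_{U_a}-A|^2da\ge c_0m$.
\end{enumerate}
The positive constants $C_0,C_1,c_0$ depend only on $k$, $\Lambda$ and $s$.
\end{lemma}
\begin{proof}
The statement is invariant under dilating $\R^n$ and multiplying $\mu$ by a constant, so we assume $m=J=1$. In this proof $C$ denotes constants depending only on $k$. We will choose $C_0\ge1$ and $\delta\in(0,1/10)$ in terms of $k,\Lambda,s$.

The singular value decomposition gives $L:\R^n\to\R^k$ and $L':\R^k\to\R^n$ with $\|L\|\le1$, $\|L'\|\le1/s$ and $LAL'=I$. Let $\nu=L_\#\mu$, and set
\begin{equation}
\Omega=\{y\in\R^k:\nu(B(y,r))>C_0r^k\hbox{ for some }r>0\},\qquad R=L^{-1}(\R^k\setminus\Omega).
\end{equation}
The set $\Omega$ is open, and Vitali's covering lemma gives $|\Omega|\le C/C_0$. Statement 2 holds because $B(x,r)\subset L^{-1}B(Lx,r)$. Let $\rho(y)={\rm dist}(y,\R^k\setminus\Omega)$. Comparing with balls centered outside $\Omega$, we have
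\begin{equation}\label{upper}
\nu(B(y,\rho(y)))\le C_0(2\rho(y))^k\quad(y\in\Omega),\qquad \nu\llcorner(\R^k\setminus\Omega)\le CC_0\,dy.
\end{equation}

\emph{The pieces.} Take a Whitney partition of unity $\sum\varphi_i=1_\Omega$ (see [ST], Chapter VI). Here $\varphi_i\ge0$ is smooth and supported in $B_i=B(y_i,\delta\rho_i)$, where $\rho_i=\rho(y_i)$, and we have $|\nabla\varphi_i|\le C/(\delta\rho_i)$ and $\sum1_{B_i}\le C$. For $a=(i,t)$ put $U_a=\{\varphi_i\circ L>t\}$. Statement 1 is immediate.

By Lemma \ref{restrict}, $(\mu\llcorner U_{i,t},T)$ is controlled by a measure of mass $p_{i,t}$, where
\begin{equation}
\int_0^1p_{i,t}\,dt\le\int\varphi_i\circ L\,d\sigma+\frac{C\Lambda\,\nu(B_i)}{\delta\rho_i}.
\end{equation}
Put $J_a=p_am_a^{-(k-1)/k}$, so that $m_aJ_a=p_am_a^{1/k}$. By (\ref{upper}), $m_{i,t}^{1/k}\le\min(1,2C_0^{1/k}\rho_i)$. Summing over $i$ gives statement 3 with $C_1=1+C\Lambda C_0^{1/k}/\delta$.

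It remains to prove statement 4, and for this we may assume $\nu(\Omega)\ge1/2$.

\emph{A vector field.} Let $\phi_\tau$ be a standard even mollifier at scale $\tau$, and let $g=\phi_\tau*1_\Omega$. Since $g\to1$ on $\Omega$ as $\tau\downarrow0$, we can fix $\tau$ so that $\int g\,d\nu\ge1/3$. Let $\Gamma$ be the gradient of the fundamental solution of the Laplacian on $\R^k$, and let $V=\Gamma*g$. Then $V$ is smooth with bounded derivatives, ${\rm div}\,V=g$, and
\begin{equation}\label{Vbounds}
\sup|V|\le C|\Omega|^{1/k}\le CC_0^{-1/k},\qquad\int|DV|^2dy=\int g^2dy\le C/C_0.
\end{equation}
The first bound uses $0\le g\le1$, $\int g=|\Omega|$ and $|\Gamma(z)|\le C|z|^{1-k}$. The second is Plancherel's theorem.

The kernel $D^2(\Gamma*\phi_\tau)$ is odd and bounded by $C(|z|+\tau)^{-k-1}$, so its integral is zero. Hence for $y\in\Omega$,
\begin{equation}\label{second}
|D^2V(y)|=\Big|\int_{\R^k\setminus\Omega}D^2(\Gamma*\phi_\tau)(y-z)\,dz\Big|\le\frac C{\rho(y)}.
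\end{equation}

We claim that
\begin{equation}\label{L2}
\int|DV|^2d\nu\le C.
\end{equation}
Outside $\Omega$ this follows from (\ref{upper}) and (\ref{Vbounds}). For $y\in\Omega$, (\ref{second}) gives
\begin{equation}
|DV(y)|^2\le C+\frac C{\rho(y)^k}\int_{B(y,\rho(y)/2)}|DV(z)|^2dz.
\end{equation}
If $|y-z|<\rho(y)/2$, then $|y-z|<\rho(z)<3\rho(y)/2$. Integrate in $y$ with respect to $\nu$, exchange the integrals, and use (\ref{upper}) at $z$. The result is at most $C+CC_0\int|DV|^2dz\le C$, which proves the claim.

\emph{The variance.} Test the first variation with $Y(x)=L'V(Lx)$, and choose $C_0$ so large that $\sup|Y|\le1/12$. We have $\tr(T\,DY)=\tr(LTL'\,DV)$ and $\tr(LAL'\,DV)=g$, with $DV$ and $g$ evaluated at $Lx$. Therefore
\begin{equation}\label{quarter}
\Big|\int\tr\big(L(T-A)L'\,DV(Lx)\big)\,d\mu\Big|\ge\frac13-\frac1{12}=\frac14.
\end{equation}
Let $m_i=\int\varphi_i\,d\nu$ and let $A_i$ be the mean of $T$ with respect to $(\varphi_i\circ L)\mu$. By (\ref{second}), $|DV-DV(y_i)|\le C\delta$ on $B_i$. Together with (\ref{L2}) this gives $\sum m_i|DV(y_i)|^2\le C$.

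Split the integral in (\ref{quarter}) using $1=1_R+\sum\varphi_i\circ L$, and replace $DV$ by $DV(y_i)$ in the $i$th term. Cauchy--Schwarz and (\ref{L2}) yield
\begin{equation}
\frac s4\le C\Lambda\,\mu(R)^{1/2}+C\Big(\sum m_i|A_i-A|^2\Big)^{1/2}+C\Lambda\delta.
\end{equation}
Choose $\delta$ so that the last term is at most $s/8$. Finally, Jensen's inequality gives $m_i|A_i-A|^2\le\int_0^1m_{i,t}|T_{U_{i,t}}-A|^2dt$. Statement 4 follows.
\qed
\end{proof}

\section{Densities}

In Section 6 the rank condition will hold only on sets where a certain error is small on average. We therefore prove Theorem \ref{finite} with an error term.

\begin{proposition}\label{density}
Let $d\ge0$ be $\mu$-integrable. Suppose that $s_k(T_U)\ge s$ for every open set $U$ with $\int_Ud\,d\mu<\mu(U)$. Let $\sigma$ control $(\mu,T)$, with $\sigma(\R^n)\le J\mu(\R^n)^{(k-1)/k}$ and $J>0$. Then for all $\lambda>0$,
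\begin{equation}
\mu\{\Theta^*>\lambda\}\le\int d\,d\mu+C\Big(\frac{J^k}\lambda\Big)^\epsilon\mu(\R^n),
\end{equation}
where $C,\epsilon>0$ depend only on $k$, $\Lambda$ and $s$.
\end{proposition}
\begin{proof}
Take the constants of Lemma \ref{split}, put $b=1+\Lambda^2$, and choose $\epsilon\le1/k$ with $k\epsilon bC_1\le c_0/2$. Define
\begin{equation}
\Phi(U)=\mu(U\cap\{\Theta^*>\lambda\})-\int_Ud\,d\mu,\qquad\psi(U)=b-|T_U|^2\in[1,b].
\end{equation}
Call $(U,j)$ \emph{admissible} if $U$ is open, $\mu(U)>0$, $j\ge0$, and $(\mu\llcorner U,T)$ is controlled by a measure of mass at most $j\mu(U)^{(k-1)/k}$. Fix $\zeta>0$, and let $Q\ge0$ be the least number such that
\begin{equation}\label{bellman}
\Phi(U)\le Q\,\psi(U)\,\mu(U)\Big(\frac{j^k+\zeta}\lambda\Big)^\epsilon
\end{equation}
for all admissible pairs. It is finite because $\Phi(U)\le\mu(U)$. We will show that $Q\le C_0^\epsilon$. The proposition then follows by taking $U=\R^n$ and letting $\zeta\downarrow0$.

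Consider an admissible pair; by continuity we may assume $j>0$. If $\int_Ud\,d\mu\ge\mu(U)$, then $\Phi(U)\le0$. If $C_0j^k>\lambda$, then (\ref{bellman}) holds with $C_0^\epsilon$ in place of $Q$.

In the remaining case, apply Lemma \ref{split} to $\mu\llcorner U$, and intersect $R$ and the $U_a$ with $U$. Statement 2 gives $\Phi(R)\le0$. Since $\Phi$ is a signed measure, statement 1 gives $\Phi(U)\le\int\Phi(U_a)\,da$. Almost every pair $(U_a,J_a)$ with $m_a>0$ is admissible, and
\begin{equation}
\Big(\frac{J_a^k+\zeta}{j^k+\zeta}\Big)^\epsilon\le\Big(1+\frac{J_a}j\Big)^{k\epsilon}\le1+k\epsilon\frac{J_a}j.
\end{equation}
Hence, by statement 3,
\begin{equation}
\Phi(U)\le Q\Big(\frac{j^k+\zeta}\lambda\Big)^\epsilon\Big(\int m_a\psi(U_a)\,da+k\epsilon bC_1\mu(U)\Big).
\end{equation}
The matrix $T_U$ is the weighted mean of $T_R$ and the $T_{U_a}$, and $\psi(R)\ge1$. The variance identity and statement 4 therefore give
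\begin{eqnarray}
\int m_a\psi(U_a)\,da&\le&\mu(U)\psi(U)-\mu(R)-\int m_a|T_{U_a}-T_U|^2da\nonumber\\
&\le&\mu(U)\,(\psi(U)-c_0).
\end{eqnarray}
So (\ref{bellman}) holds for this pair with $(1-c_0/2b)Q$ in place of $Q$. We conclude that $Q\le\max\{C_0^\epsilon,(1-c_0/2b)Q\}$, and thus $Q\le C_0^\epsilon$.
\qed
\end{proof}

\medskip\noindent{\bf Proof of \ref{finite}.}
All means of $T$ lie in ${\cal K}$, and $s_k$ has a positive minimum there. Apply the proposition with $d=0$.
\qed
\medskip

The rank condition cannot be weakened. If $A\in{\cal K}$ has rank less than $k$, let $\mu$ be a Gaussian measure on the range of $A$ and let $T\equiv A$. Integration by parts shows that the first variation is controlled by a finite measure, while the density is infinite almost everywhere.

\begin{corollary}\label{msfinite}
\emph{(Michael--Simon Inequality in $\R^n$)}
Let ${\cal K}$, $\mu$, $T$ and $\sigma$ be as in Theorem \ref{finite}.
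\begin{enumerate}
\item If $\Theta^*\ge1$ almost everywhere, then $\mu(\R^n)^{(k-1)/k}\le C\sigma(\R^n)$.
\item If $\mu=\theta{\cal H}^k\llcorner E$ is rectifiable, then $\mu(\R^n)\le C\,{\cal H}^k(E)^{1/k}\sigma(\R^n)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For a suitable $\lambda_0$, at least half of $\mu$ has $\Theta^*\le\lambda_0J^k$. In the first case this forces $\lambda_0J^k\ge1$. In the second, $\Theta^*$ is a fixed multiple of $\theta$, so $\mu(\R^n)\le CJ^k{\cal H}^k(E)$. Take the infimum over the allowed values of $J$.
\qed
\end{proof}

The second form bounds mass by size and first variation, so it applies to chains with any coefficient group.

Now let $F$ be a positive $C^1$ integrand on the Grassmannian of $k$-planes. Its stress is a continuous function of the plane. The \emph{atomic condition} of [DDG] asks that the mean stress with respect to any probability measure have rank at least $k$, with equality only for Dirac masses. So Theorem \ref{finite} and Corollary \ref{msfinite} hold for all such integrands. For hypersurfaces, convexity is enough.

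\begin{corollary}
\emph{(Hypersurfaces)}
Let $k=n-1$ and let $F$ be a norm on covectors with $|\xi|\le F(\xi)\le\kappa|\xi|$. Then Theorem \ref{finite} and Corollary \ref{msfinite} hold for the energy $\int F(\xi)\,d{\cal H}^{n-1}$, where $\xi$ is the unit conormal. The constants depend only on $n$ and $\kappa$.
\end{corollary}
\begin{proof}
Differentiating the cofactor matrix shows that the stress is $F(\xi)I-\xi(\cdot)u$, where $u$ is a subgradient of $F$ at $\xi$. A mean of such stresses has the form $t(I-N)$, where $1\le t\le\kappa$ and $N$ is a mean of the operators $\xi(\cdot)u/F(\xi)$. Give $\R^n$ the norm whose dual is $F$. These rank one operators then have $2$-summing norm one, so $\sum|\lambda_i(N)|^2\le1$ by (\ref{weyl}). The eigenvalue $1$ thus occurs at most once, and $I-N$ has rank at least $n-1$. The matrices with $|N|\le\kappa$ and $\sum|\lambda_i(N)|^2\le1$ form a compact set, so $s_k(I-N)$ is bounded below in terms of $n$ and $\kappa$.
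\qed
\end{proof}

In a normed space, the Hausdorff, Holmes--Thompson and [AD] areas of hypersurfaces are all given by norms on covectors; see [AT], where the last is called mass*. Putting the unit ball in John position makes the constants depend only on $n$.

\section{Windows}

We return to a general Banach space. Balls there are not totally bounded, so we must first find a place where $\mu$ is. For $E\subset\X$, let $E_t$ be its open $t$-neighborhood. The following lemma does not involve $T$.

\begin{lemma}\label{window}
\emph{(Existence of Windows)}
For $0<\eta\le1/4$ there are $N$ and $\kappa$, depending only on $k$ and $\eta$, with the following property. Let $\mu\ne0$ have $\Theta_*\ge1$ almost everywhere. Let $\sigma(\X)\le J\mu(\X)^{(k-1)/k}$, where $0<\kappa J^k\le1$. Then there are $r>0$ and a set $Z$ of at most $N$ points such that $W=\mu(Z_r)$ satisfies
\begin{equation}\label{win}
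0<W\le\kappa J^kr^k,\qquad\mu(Z_r\setminus Z_{\eta r})+r\sigma(Z_r)\le\eta W.
\end{equation}
\end{lemma}
\begin{proof}
Put $\tau=\eta/12$ and $\delta=\eta/3$. Choose $\alpha\in(0,1]$ with $\delta^{k\alpha}\ge1-\tau$, and then $\lambda\in(0,1)$ with $2\cdot6^{2k}\lambda^\alpha\le\tau$. Set $\kappa=2\cdot8^{1/\alpha}$ and $N=(10/\delta)^k/\lambda$.

Let $m=\mu(\X)$ and $\ell=m^{1/k}/J$, so that $\ell\sigma(\X)\le m$. There are $c>0$ and a Borel set $G$ with $\mu(G)\ge m/2$ on which $\Theta_*\ge1$ and $\mu(B(x,t))\ge ct^k$ for all $t\le\ell$. For nonempty Borel sets $E\subset G$ and $0<t\le\ell$, define
\begin{equation}
H(E,t)=\mu(E_t)+t\sigma(E_t),\qquad Q=\sup_{E,t}\frac{\mu(E)\,t^{k\alpha}}{H(E,t)^{1+\alpha}}.
\end{equation}
Since $H(E,t)\ge\max\{\mu(E),ct^k\}$, we have $Q\le c^{-\alpha}$. The pair $(G,\ell)$ shows that $Q\ge\frac14(2J^k)^{-\alpha}$. Fix $(E,r)$ for which the quotient is at least $(1-\tau)Q$, and write $H=H(E,r)$. As $\mu(E)\le H$, we get $(r^k/H)^\alpha\ge Q/2$. Hence
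\begin{equation}
H\le\kappa J^kr^k.
\end{equation}

\emph{Thin points are few.} Put $a=\lambda H/r^k$, so that $a<1$. Let
\begin{equation}
E''=\{x\in E:H(\{x\},\delta r)<a(\delta r/10)^k\},\qquad E'=E\setminus E''.
\end{equation}
For $x\in E''$, let $\rho(x)$ be the largest $t\le\delta r$ with $H(\{x\},t)\ge at^k$. It exists because $\Theta_*>a$ and $H$ is monotone in $t$. We have $\rho(x)\le\delta r/10$, and therefore $H(\{x\},6\rho(x))\le a(6\rho(x))^k$.

Choose disjoint balls $B(x_i,\rho_i)$, with $x_i\in E''$ and $\rho_i=\rho(x_i)$, such that the balls $B(x_i,5\rho_i)$ cover $E''$. There are countably many, since each has positive measure. The definition of $Q$, applied to the pair $(E\cap B(x_i,5\rho_i),\rho_i)$, gives
\begin{equation}
\mu(E\cap B(x_i,5\rho_i))\le Q\,(6^ka\rho_i^k)^{1+\alpha}\rho_i^{-k\alpha}\le6^{2k}Qa^\alpha H(\{x_i\},\rho_i).
\end{equation}
The disjoint balls lie in $E_r$, so $\sum H(\{x_i\},\rho_i)\le H$. Thus
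\begin{equation}
\mu(E'')\le6^{2k}\lambda^\alpha QH^{1+\alpha}r^{-k\alpha}\le2\cdot6^{2k}\lambda^\alpha\mu(E)\le\tau\mu(E).
\end{equation}

\emph{Thick points carry the mass.} Applying the definition of $Q$ to $(E',\delta r)$, we find
\begin{equation}
H(E',\delta r)^{1+\alpha}\ge\frac{\mu(E')(\delta r)^{k\alpha}}Q\ge(1-\tau)^3H^{1+\alpha}.
\end{equation}
So $H-H(E',\delta r)\le3\tau H$. Since $\delta\le1/2$, it follows that
\begin{equation}\label{rest}
\mu(E_r\setminus E'_{\delta r})+r\sigma(E_r)\le6\tau H=\eta H/2.
\end{equation}
The left side equals $H-\mu(E'_{\delta r})$, so $\mu(E'_{\delta r})\ge H/2$.

Let $Z$ be a maximal subset of $E'$ with mutual distances at least $2\delta r$. The balls $B(z,\delta r)$ are disjoint and lie in $E_r$, and each has $H(\{z\},\delta r)\ge H/N$. Hence $Z$ has at most $N$ points. Moreover
\begin{equation}
E'_{\delta r}\subset Z_{\eta r}\subset Z_r\subset E_r.
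\end{equation}
Therefore $H/2\le W\le H$, and (\ref{win}) follows from (\ref{rest}).
\qed
\end{proof}

\section{The Inequality}

We can now prove the main theorem. By Lemmas \ref{areas} and \ref{uap}, the following statement contains Theorem \ref{main}.

\begin{theorem}\label{general}
Let $\X$ have the uniform metric approximation property with function $\varrho$, and let $\beta<1/(k-1)$. Let $\mu$, $T$ and $\sigma$ satisfy these conditions:
\begin{enumerate}
\item Each $T(x)$ is a $k$-stress with constant $\beta$.
\item $\Theta_*(\mu,x)\ge1$ for $\mu$-almost every $x$.
\item $\sigma$ controls $(\mu,T)$.
\end{enumerate}
Then $\mu(\X)^{(k-1)/k}\le C\sigma(\X)$, where $C$ depends only on $k$, $\beta$ and $\varrho$.
\end{theorem}
\begin{proof}
Put $b=k\sqrt\beta$. By (\ref{beta}) there is $\Delta\in(0,1]$ with
\begin{equation}\label{gap}
(1+\Delta)\,b\sqrt{k-1}<k-\Delta.
\end{equation}
Let $\eta=\Delta/(50k)$, and take $N$ and $\kappa$ from Lemma \ref{window}. Suppose that $\mu\ne0$ and $\sigma(\X)\le J\mu(\X)^{(k-1)/k}$ with $J>0$. We must bound $J$ from below, so we may assume $\kappa J^k\le1$. Let $Z$, $r$ and $W$ be given by that lemma.

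\emph{Cutting off.} Let $h:\R\to[0,1]$ be $C^1$, equal to $1$ on $(-\infty,\eta r]$ and to $0$ on $[r,\infty)$, with $|h'|\le2/r$. Put $\mu'=h({\rm dist}(\cdot,Z))\mu$ and $W'=\mu'(\X)$. Then $(1-\eta)W\le W'\le W$. By Lemma \ref{restrict} and (\ref{win}), $(\mu',T)$ is controlled by a measure $\sigma'$ carried by $Z_r$, with
\begin{equation}\label{sigmaprime}
\sigma'(\X)\le2k\eta W/r.
\end{equation}

\emph{Most of the trace is seen in bounded dimension.} Choose $S$ fixing $Z$, with $\|S\|\le1+\eta$ and rank $n\le\varrho(N,\eta)$. Also choose finite rank operators $S_j$ fixing $Z$, with $\|S_j\|\le2$, which converge pointwise to the identity on a separable subspace containing the ranges of $T$. By Lemma \ref{stresslemma}, $\tr(S_jT)\to k$ pointwise and boundedly.

The field $Y(x)=(S_j-S)x$ vanishes on $Z$, so $\|Y\|\le4r$ on $Z_r$. Multiplying it by a cutoff on the range of $S_j-S$ gives a test field which is unchanged near $Z_r$. Testing with this field and letting $j\to\infty$, we get
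\begin{equation}
\int(k-\tr(ST))\,d\mu'\le4r\sigma'(\X)\le16k\eta W'.
\end{equation}
The function $d=(k(1+\eta)-\tr(ST))/\Delta$ is non-negative by Lemma \ref{stresslemma}, and
\begin{equation}\label{deficit}
\int d\,d\mu'\le\frac{17k\eta}\Delta W'\le\frac25W'.
\end{equation}

\emph{Projecting.} Let $F$ be the range of $S$. Identify it with $\R^n$ by a Euclidean norm satisfying $\|y\|\le|y|\le\sqrt n\|y\|$. Put $\hat\mu=S_\#\mu'$. Let $\hat T(y)$ and $\hat d(y)$ be the conditional expectations of $ST(x)|_F$ and $d(x)$ with respect to $\mu'$, given $Sx=y$. Then $|\hat T|\le2kn$. Testing with fields of the form $Y\circ S$ shows that $S_\#\sigma'$ controls $(\hat\mu,\hat T)$.

Let $U\subset F$ be open with $\int_U\hat d\,d\hat\mu<\hat\mu(U)$, and put $A=\hat T_U$. Then $\tr A\ge k-\Delta$. Since $\pi_2$ is an ideal norm, Lemma \ref{stresslemma} and (\ref{weyl}) give $\sum|\lambda_i(A)|^2\le(1+\Delta)^2b^2$. By (\ref{gap}) and Cauchy--Schwarz, any matrix with these two properties has at least $k$ nonzero eigenvalues. Such matrices with $|A|\le2kn$ form a compact set, and only finitely many values of $n$ occur. Hence $s_k(A)\ge s$ for some $s>0$ depending only on $k$, $\beta$ and $\varrho$.

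Proposition \ref{density} therefore applies to $(\hat\mu,\hat T,\hat d)$. By (\ref{sigmaprime}) and (\ref{win}),
\begin{equation}
\frac{\sigma'(\X)}{(W')^{(k-1)/k}}\le\frac{4k\eta W^{1/k}}r\le\kappa^{1/k}J.
\end{equation}
The map $S:\X\to(F,|\cdot|)$ is $2\sqrt n$-Lipschitz, and $\mu'=\mu$ on the open set $Z_{\eta r}$. So $\Theta^*(\hat\mu,Sx)\ge(2\sqrt n)^{-k}$ for almost every $x\in Z_{\eta r}$, and these points have $\mu'$-measure at least $(1-\eta)W'\ge\frac9{10}W'$. With $\lambda=\frac12(2\sqrt n)^{-k}$, the proposition and (\ref{deficit}) give
\begin{equation}
\frac9{10}\le\frac25+C\Big(\frac{\kappa J^k}\lambda\Big)^\epsilon.
\end{equation}
This bounds $J$ from below in terms of $k$, $\beta$ and $\varrho$.
\qed
\end{proof}

\section{Supports and Compactness}

In this section we assume either the hypotheses of Theorem \ref{general}, or those of Theorem \ref{finite} together with $\Theta_*\ge1$ almost everywhere. The constants have the same dependence as in those theorems. Both sets of hypotheses pass to the open sets of Lemma \ref{restrict}.

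\begin{corollary}
\emph{(Sobolev Inequality)}
Let $u\ge0$ be a bounded cylindrical function, and let $w$ be a bounded Borel function with $\|du\circ T\|\le w$. Then
\begin{equation}
\Big(\int u^{k/(k-1)}d\mu\Big)^{(k-1)/k}\le C\Big(\int w\,d\mu+\int u\,d\sigma\Big).
\end{equation}
\end{corollary}
\begin{proof}
By Minkowski's inequality, the left side is at most $\int_0^\infty\mu\{u>t\}^{(k-1)/k}dt$. Apply the Michael--Simon inequality to $\mu\llcorner\{u>t\}$, using Lemma \ref{restrict}.
\qed
\end{proof}

For a $k$-stress, $\|du\circ T\|$ is at most $k$ times the norm of the tangential derivative of $u$.

\begin{corollary}\label{thin}
\emph{(Lower Density Bounds)}
\begin{enumerate}
\item If $x\in\spt\,\mu$ and $\sigma\le H\mu$ on $B(x,r)$, then $\mu(B(x,r))\ge c\min(r,1/H)^k$.
\item For every $r>0$, $\ \mu\{x:\mu(B(x,r))<cr^k\}\le Cr\sigma(\X)$.
\end{enumerate}
\end{corollary}
\begin{proof}
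Let $m(t)=\mu(B(x,t))$. Restricting to balls, we have for almost every $t$
\begin{equation}\label{ode}
m(t)^{(k-1)/k}\le C\big(\sigma(B(x,t))+m'(t)\big).
\end{equation}
In the first case, $(m^{1/k})'\ge1/(2kC)$ for almost every $t<r$ with $m(t)^{1/k}\le1/(2CH)$. This gives the first statement.

For the second, fix $a\in(0,1)$ with $2^{k+1}Ca\le a^{(k-1)/k}$, and let $c=10^{-k}a$. Suppose $\Theta_*(\mu,x)\ge1$ and $m(r)<cr^k$. Let $\rho$ be the largest $t\le r$ with $m(t)\ge at^k$; then $\rho<r/10$. Since $m(2\rho)<a(2\rho)^k$, there is $t\in(\rho,2\rho)$ where (\ref{ode}) holds and $m'(t)\le2^ka\rho^{k-1}$. Hence $\sigma(B(x,2\rho))\ge a^{(k-1)/k}\rho^{k-1}/(2C)$, and so
\begin{equation}
\mu(B(x,10\rho))<a(10\rho)^k\le C'r\,\sigma(B(x,2\rho)).
\end{equation}
Select disjoint balls $B(x,2\rho)$ whose fivefold enlargements cover all such points, and sum.
\qed
\end{proof}

The compactness theorem of [AD] assumes that the supports lie in a compact set. For a stationary chain with compact boundary, compactness of the support is automatic.

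\begin{corollary}
If $\spt\,\sigma$ is compact, then $\spt\,\mu$ is compact and lies within distance $C\mu(\X)^{1/k}$ of $\spt\,\sigma$.
\end{corollary}
\begin{proof}
A point of $\spt\,\mu$ at distance at least $r$ from $\spt\,\sigma$ is the center of an $r$-ball of measure at least $cr^k$. This gives the distance bound. It also shows that a $2r$-separated set of such points is finite, so $\spt\,\mu$ is totally bounded.
\qed
\end{proof}

Finally we obtain an anisotropic form of Allard's compactness theorem. We use the main result of [DDG]: if an integrand satisfies the atomic condition, then a varifold whose first variation is a Radon measure and whose lower density is positive almost everywhere is rectifiable.

\begin{theorem}
Let $F$ satisfy the atomic condition, and let $\{V_j\}$ be a sequence of $k$-varifolds in $\R^n$ satisfying these conditions:
\begin{enumerate}
\item The supports lie in a fixed compact set.
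\item The weight measures $\mu_j$ have $\Theta_*\ge1$ almost everywhere.
\item The masses and the total first variations with respect to $F$ are at most $q$.
\end{enumerate}
Then a subsequence converges to a rectifiable varifold with $\Theta_*\ge c(F)>0$ almost everywhere.
\end{theorem}
\begin{proof}
Pass to a weakly convergent subsequence, and let $\mu$ be the weight of the limit. The limit has total first variation at most $q$.

Fix $r>0$ and take $c$ from Corollary \ref{thin}. If $\mu(B(x,2r))<cr^k$, then for large $j$ every $y\in B(x,r/2)$ has $\mu_j(B(y,r))<cr^k$. A compact set of such points $x$ is covered by finitely many of these balls, and by Corollary \ref{thin} their union has $\mu_j$-measure at most $Crq$ for large $j$. Therefore
\begin{equation}
\mu\{x:\mu(B(x,2r))<cr^k\}\le Crq.
\end{equation}
Take $r=2^{-i}$ and apply the Borel--Cantelli lemma. We find $\Theta_*(\mu,x)\ge4^{-k}c$ for $\mu$-almost every $x$, and rectifiability follows from [DDG].
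\qed
\end{proof}

\begin{center}
References
\end{center}

\footnotesize

[AD] T. Adams, Flat chains in Banach spaces, J. Geom. Anal. {\bf 18} (2008), 1--28; arXiv:math/0411309.

[A1] W. Allard, On the first variation of a varifold, Ann. of Math. {\bf 95} (1972), 417--491.

[A2] W. Allard, A characterization of the area integrand, Symposia Math. {\bf 14} (1974), 429--444.

[A3] W. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. {\bf 44} (1986), 1--28.

[AT] J. C. \'Alvarez Paiva and A. Thompson, Volumes on normed and Finsler spaces, in \emph{A Sampler of Riemann--Finsler Geometry}, MSRI Publ. {\bf 50} (2004), 1--48.

[ADHR] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, Geom. Funct. Anal. {\bf 29} (2019), 639--658.

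[ASW] R. Ayoush, D. Stolyarov and M. Wojciechowski, Sobolev martingales, Rev. Mat. Iberoam. {\bf 37} (2021), 1225--1246.

[BI1] D. Burago and S. Ivanov, On asymptotic volume of tori, Geom. Funct. Anal. {\bf 5} (1995), 800--808.

[BI2] D. Burago and S. Ivanov, Minimality of planes in normed spaces, Geom. Funct. Anal. {\bf 22} (2012), 627--638.

[DH] T. De Pauw and R. Hardt, Rectifiable and flat $G$ chains in a metric space, Amer. J. Math. {\bf 134} (2012), 1--69.

[DV] T. De Pauw and I. Vasilyev, On the existence of mass minimizing rectifiable $G$ chains in finite dimensional normed spaces, arXiv:1812.04520.

[DDG] G. De Philippis, A. De Rosa and F. Ghiraldin, Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies, Comm. Pure Appl. Math. {\bf 71} (2018), 1123--1148.

[DP] G. De Philippis and A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, preprint.

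[DR] G. De Philippis and F. Rindler, On the structure of ${\cal A}$-free measures and applications, Ann. of Math. {\bf 184} (2016), 1017--1039.

[DT] A. De Rosa and R. Tione, Regularity for graphs with bounded anisotropic mean curvature, Invent. Math. {\bf 230} (2022), 463--507.

[GR] M. Gromov, Filling Riemannian manifolds, J. Differential Geom. {\bf 18} (1983), 1--147.

[GU] L. Guth, Metaphors in systolic geometry, arXiv:1003.4247.

[IV] S. Ivanov, Volumes and areas of Lipschitz metrics, St. Petersburg Math. J. {\bf 20} (2009), 381--405.

[MS] J. Michael and L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. {\bf 26} (1973), 361--379.

[PR] A. Pe{\l}czy\'nski and H. Rosenthal, Localization techniques in $L^p$ spaces, Studia Math. {\bf 52} (1975), 263--289.

[PI] A. Pietsch, \emph{Eigenvalues and $s$-Numbers}, Cambridge Univ. Press, Cambridge, 1987.

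[ST] E. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, Princeton N.J., 1970.

[WE] S. Wenger, Isoperimetric inequalities of Euclidean type in metric spaces, Geom. Funct. Anal. {\bf 15} (2005), 534--554.

\end{document}
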